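\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{int}

\title[Diffeomorphism finiteness in dimension four]{Diffeomorphism finiteness for four-manifolds with volume bounded above and injectivity radius bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
With no assumption on curvature, we prove that an upper bound on the volume and a lower bound on the injectivity radius allow only finitely many diffeomorphism types of closed four-manifolds. This settles the remaining dimension in a finiteness theorem of Grove, Petersen and Wu.
\end{abstract}
\maketitle

\section{Introduction}
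We prove the following finiteness theorem.

\begin{theorem}
For every $V>0$, the closed connected Riemannian $4$-manifolds satisfying
$$\Vol(M)\leq V\inj(M)^4$$
belong to finitely many diffeomorphism types.
\end{theorem}

Berger \cite{berger} and Croke \cite{croke} bounded volumes from below in terms of the injectivity radius by averaging over the Liouville measure. Yamaguchi \cite{yamaguchi} deduced that a bound on $\Vol/\inj^n$ leaves finitely many homotopy types. Grove, Petersen and Wu \cite{gpw} obtained finitely many homeomorphism types for $n\neq3$ and finitely many diffeomorphism types for $n\neq 3,4$, and geometrization has since supplied the case $n=3$. Their passage from homeomorphism to diffeomorphism fails for $n=4$, where a topological manifold can carry infinitely many smooth structures. The previous results in that dimension known to us assume a curvature bound. Anderson and Cheeger \cite{ac} prove theorem 1.1 under an additional lower Ricci bound. For noncollapsed manifolds of bounded diameter, finiteness is due to Cheeger and Naber \cite{cn} under a two-sided Ricci bound, and to Pro and Wilhelm \cite{pw} under a lower sectional curvature bound.

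Like Lytchak, Nagano and Stadler \cite{lns}, we study a four-manifold through its distance spheres. Let $\mathcal M$ be the class of closed connected Riemannian $4$-manifolds with $\inj\geq10$ and $\Vol\leq 10^4V$. Give a geodesic sphere $S(p,r)$ the distance of the ambient manifold, and write $\Diff_\epsilon$ for the diffeomorphisms that move every point by less than $\epsilon$. The main step is the following.

\begin{lemma}
For every $\delta>0$ there is an $\epsilon=\epsilon(\delta,V)>0$ with the following property. If $M\in\mathcal M$, $p\in M$, $0<r\leq1$ and $0\leq k\leq4$, then every map $S^k\to\Diff_{\epsilon r}(S(p,r))$ is homotopic in $\Diff_{\delta r}(S(p,r))$ to the constant map at the identity.
\end{lemma}

The difficulty is that $\epsilon$ must not depend on $M$. We have no uniform control of the exponential maps, and we do not know whether limits of these spheres are manifolds. We instead factor a small diffeomorphism into two that are supported in handlebodies. The room to do this comes from volume estimates, obtained by averaging an inequality along minimizing geodesics (lemma 2.1). The same estimates give the spheres fine triangulations of bounded size (lemma 2.2). Together with lemma 1.1, this yields a continuous family of diffeomorphisms between unit balls of two manifolds, which can be glued (lemma 2.3). Section 3 derives the theorem from these lemmas, and section 4 proves them.

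\section{Notation and Preliminaries}

The letter $C$ denotes constants depending only on $V$. Spaces of smooth maps carry the $C^\infty$ topology. The \emph{displacement} of a map $f$ between subsets of a metric space is $\sup d(x,f(x))$. Corners are rounded, and piecewise smooth diffeomorphisms of $3$-manifolds are smoothed along collars, without comment. Both can be done in compact families by arbitrarily $C^0$-small changes.

We use the following results on $3$-manifolds. All manifolds in (T2)--(T4) are orientable, and weakly contractible spaces are nonempty.
\begin{itemize}
\item[(T1)] The inclusion $O(4)\to\Diff(S^3)$ is a homotopy equivalence. The group $\Diff(D^3\text{ rel }\partial)$ is contractible, and so is the space of proper embeddings of a disk in $D^3$ with given boundary values \cite{smale}.
\item[(T2)] Let $X,X'$ be compact, connected and irreducible, with nonempty boundary. Let $f:X\to X'$ be a homotopy equivalence restricting to a diffeomorphism of boundaries. Then the diffeomorphisms homotopic to $f$ rel $\partial X$ form a weakly contractible space \cite{waldhausen,hatcher,ivanov,smale}.
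\item[(T3)] Let $G$ be a compact surface without closed components and let $N$ be irreducible. Let $e:G\to N$ be a proper embedding that is $\pi_1$-injective on each component. Then the proper embeddings homotopic to $e$ rel $\partial G$ form a weakly contractible space \cite[Corollary 5.5]{waldhausen}, \cite{surfaces}. (One reduces to compact $N$ by exhaustion, and to connected $G$ by cutting along one component at a time.)
\item[(T4)] For $X$ as in (T2), the group $\pi_1X$ is residually finite \cite{hempelrf}. Hence each of its surjective endomorphisms is injective.
\end{itemize}
We also use the loop theorem, and the asphericity of orientable irreducible $3$-manifolds without closed components \cite{hempel}.

Our first lemma is not new. The lower bound is Croke's \cite{croke}, and the upper bound follows from the sharp comparison in \cite{bvc}. We include a short proof of the form we need.

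\begin{lemma}
If $M\in\mathcal M$, $p\in M$ and $0<s\leq4$, then $C^{-1}s^4\leq\Vol B(p,s)\leq Cs^4$.
\end{lemma}

A \emph{normalized sphere} $Y$ is a sphere $S(p,r)\subset M\in\mathcal M$ with $r\leq1$, with all distances divided by $r$. The rescaled manifold still has $\inj\geq10$ and satisfies the estimates of lemma 2.1. For $x,y\in Y$ with $0<d(x,y)<2$, the three points $p,x,y$ do not lie on a common minimizing geodesic. Thus $d(x,\cdot)|_Y$ has no critical values in $(0,2)$, and closed metric balls of $Y$ of radius less than $2$ are smooth $3$-balls. This has three consequences.
\begin{itemize}
\item[(Y1)] Suppose that the frontier of a compact set has diameter $s\leq1$, and that its interior misses some set of diameter greater than $2s$. Then the set has diameter at most $2s$. Indeed, the frontier lies in a ball of radius $s$, whose complement is connected. Likewise, a closed connected surface of diameter $s<1/2$ has a \emph{small side} of diameter at most $2s$. The small sides of two disjoint such surfaces are nested or disjoint.
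\item[(Y2)] For small $\epsilon$, two $\epsilon$-close maps from a finite complex of dimension at most $7$ into $Y$ are homotopic with tracks of diameter at most $C\epsilon$. The homotopy can be stationary on a subcomplex where they agree. This follows by induction over the skeleta of a fine subdivision.
\item[(Y3)] There is an absolute $c_0>0$ such that $Y$ has no open cover of multiplicity at most $3$ by sets of diameter at most $3c_0$. Otherwise the same induction would factor the identity of $Y\cong S^3$, up to homotopy, through a two-dimensional nerve.
\end{itemize}
Call a set \emph{large} if its diameter is at least $c_0$. We always take $\delta$ so small that the multiples $C\delta$ which occur are much less than $c_0$.

A \emph{$\delta$-skeleton} of $Y$ is a compact connected $3$-dimensional submanifold $\Gamma$ with $\diam\Gamma\geq2c_0$, such that $Y\setminus\Int\Gamma$ is cut by disjoint properly embedded disks into $3$-balls of diameter at most $\delta$. Every point of $Y$ is within $\delta$ of $\Gamma$.

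By lemma 2.1, a maximal $\delta$-separated subset of $Y$ splits into $\nu\leq C$ subsets, each $10\delta$-separated. Let $u_1,\dots,u_\nu$ be the distance functions from these subsets. Together with radii $s_a\in(2\delta,3\delta)$ they form a \emph{$\delta$-system}. Put
$$B_a=\{u_a<s_a\},\qquad\Sigma_a=\{u_a=s_a\},$$
$$A(t)=\{x\in Y:\ |u_a(x)-s_a|<t\text{ for at least two indices }a\}.$$
The sets $B_a$ cover $Y$, and each $\Sigma_a$ is a disjoint union of $2$-spheres of diameter at most $6\delta$. By Sard's theorem the $\Sigma_a$ are in general position for almost all radii.

\begin{lemma}
Let $Y$ be a normalized sphere.
\begin{itemize}
\item[(a)] For a $\delta$-system in general position and any $t>0$, the set $A(t)$ contains a $C\delta$-skeleton.
\item[(b)] There is a finite list of smooth triangulations of $S^3$, depending only on $\delta$ and $V$, such that some diffeomorphism $S^3\to Y$ takes all simplices of one of them to sets of diameter at most $\delta$.
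\end{itemize}
\end{lemma}

\begin{lemma}
There is a $\delta=\delta(V)>0$ with the following property. Let $M,M'\in\mathcal M$ be isometrically embedded in one metric space. Suppose that there are smooth embeddings $\Phi_p:B(p,1)\to M'$ of displacement at most $\delta$, depending smoothly on $p\in M$. Then $M$ and $M'$ are diffeomorphic.
\end{lemma}

\section{Proof of theorem 1.1 assuming lemmas 1.1, 2.1, 2.2, 2.3}

\begin{proof}
After scaling, it suffices to find two diffeomorphic terms in any sequence $M_i\in\mathcal M$. By lemma 2.1 and Gromov's precompactness theorem, we may assume that the $M_i$ lie in one compact metric space and converge there to a set $M_\infty$.

Let $\delta<1$ be as in lemma 2.3, and put $r_0=\delta/10$ and $\epsilon_5=\delta/2$. For $k=4,\dots,0$, use lemma 1.1 to choose $\epsilon_k\leq\epsilon_{k+1}/10$ such that, for spheres of radius $r\in[r_0,1]$, maps $S^k\to\Diff_{5\epsilon_k}$ are null-homotopic in $\Diff_{\epsilon_{k+1}/2}$. Let $\eta$ be much smaller than $\epsilon_0$.

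We first compare single spheres. Along a path $(p_s,r_s)$ of centers and radii in one manifold, the time-dependent vector field
$$\big(\dot r_s-\partial_sd(p_s,\cdot)\big)\nabla d(p_s,\cdot)$$
transports the spheres $S(p_s,r_s)$ with speed at most $|\dot p_s|+|\dot r_s|$. So there are diffeomorphisms
\begin{equation}\label{move}
S(p,r)\to S(p',r')\quad\text{of displacement at most }d(p,p')+|r-r'|.
\end{equation}
Choose a finite $\eta$-net $(p^\alpha,r^\alpha)$ in $M_\infty\times[r_0,1]$, and points $p_i^\alpha\in M_i$ converging to $p^\alpha$. Triangulate each $S(p_i^\alpha,r^\alpha)$ with mesh at most $\eta$ by lemma 2.2(b). Along a subsequence, the model triangulation for each $\alpha$ is independent of $i$, and the images of its vertices converge.

Let $M,M'$ be two late terms of this subsequence. For each $\alpha$, their spheres are related by a diffeomorphism of displacement at most $3\eta$. Since small balls in $M'$ are contractible, there is a smooth map $F:M\to M'$ of displacement at most $\eta$. By \eqref{move}, for every $(p,r)\in M\times[r_0,1]$ there is a diffeomorphism $S(p,r)\to S(F(p),r)$ of displacement at most $\epsilon_0$.

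Next we choose these diffeomorphisms continuously. Triangulate $M\times[r_0,1]$ so finely that, over each simplex, both sphere bundles have trivializations in which points move by at most $\epsilon_0/2$. Suppose a continuous choice of displacement at most $\epsilon_k$ has been made over the $k$-skeleton. Over the boundary of a $(k+1)$-simplex it becomes a family of diffeomorphisms between two fixed spheres, of displacement at most $2\epsilon_k$. Composing with the inverse of one member gives a map $S^k\to\Diff_{5\epsilon_k}$. The choice therefore extends over the simplex, with displacement at most
$$2\epsilon_k+\epsilon_{k+1}/2+\epsilon_0\leq\epsilon_{k+1}.$$
After five steps and a smooth approximation we have a smooth family of displacement less than $\delta$.

In polar coordinates the family consists of diffeomorphisms $\phi_{p,r}:S_pM\to S_{F(p)}M'$ of unit tangent spheres. By (T1), the section $p\mapsto\phi_{p,r_0}$ is homotopic to a section of linear isometries. Use such a homotopy to define $\phi_{p,r}$ for $0<r<r_0$, so that for small $r$ it is a linear isometry independent of $r$. Then
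$$\Phi_p(\exp_prv)=\exp_{F(p)}\big(r\phi_{p,r}(v)\big)$$
defines smooth embeddings of $B(p,1)$, depending smoothly on $p$. On $B(p,r_0)$ their displacement is at most $2r_0+\eta<\delta$. By lemma 2.3, $M$ and $M'$ are diffeomorphic.
\end{proof}

\section{Proofs of lemmas 1.1, 2.1, 2.2, 2.3}

We begin with lemmas 2.1 and 2.2, which are used in the proof of lemma 1.1.

\begin{proof}[Proof of lemma 2.1]
Fix $R\leq4$, and put $W(r)=\Vol B(p,\min\{r,R\})$ and $v(r)=W(r)/r^4$. We show that $v(c)\leq Cv(R)$ for $0<c\leq R$. Taking $R=4$ then gives the upper bound, and letting $c\to0$ gives the lower bound.

For $c\leq R/4$ define
$$\sigma(r)=\sqrt{(r^2-c^2)_+}+\big(R-\sqrt{R^2-c^2}\big)(2r/R-1)_+ .$$
Since $2R<\inj M$, a maximal geodesic segment $\gamma$ in $B(p,R)$ has length at most $2R$. Put $r(t)=d(p,\gamma(t))$. If $\gamma$ meets $B(p,c)$, then $\sigma(r(t))$ goes from $R$ to $0$ and back, so its total variation is at least the length of $\gamma$. Hence for every $\gamma$,
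$$\int_{r<c}dt\leq\int_{r>c}\big(\sigma'(r)|\dot r|-1\big)_+dt.$$
Integrating over all such segments by Santal\'o's formula gives
$$W(c)\leq\int_{c<r<R}\kappa(\sigma'(r))\,d\mathrm{vol},$$
where $\kappa(a)$ is the average of $(a|x_1|-1)_+$ over $x\in S^3$.

Let $k(\lambda)=\kappa(\lambda/\sqrt{\lambda^2-1})$, a decreasing function of $\lambda>1$. For $r<R/2$ the integrand is $k(r/c)$. For $r>R/2$ it is at most $C(c/R)^5$, because $\sigma'\leq1+Cc^2/R^2$ there and $\kappa(a)\leq C(a-1)^{5/2}$. Therefore
$$W(c)\leq\int_1^\infty\big(W(\lambda c)-W(c)\big)|k'(\lambda)|\,d\lambda+C(c/R)^5W(R).$$
In $\mathbb R^4$, with $R=\infty$, the inequality along each line is an equality. This shows that $\int_1^\infty(\lambda^4-1)|k'|\,d\lambda=1$. With $d\mu=\lambda^4|k'|\,d\lambda$ we obtain
$$\int_1^\infty\big(v(\lambda c)-v(c)\big)\,d\mu\geq-C\frac cR\,v(R).$$

Put $\tilde v(r)=v(r)+C_1v(R)\min\{r/R,1\}$. If $C_1$ is large, then $\int(\tilde v(\lambda c)-\tilde v(c))\,d\mu>0$ for all $c\leq R/4$. So the maximum of $\tilde v$ on any interval $[c,\infty)$ is attained in $[R/4,\infty)$, where $\tilde v\leq(4^4+C_1)v(R)$.
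\end{proof}

\begin{proof}[Proof of lemma 2.2]
\emph{Step 1. A partition into balls.}
Fix a $\delta$-system in general position. For $a=0,\dots,\nu$ we construct a finite family of closed $3$-balls, called cells, with disjoint interiors. Their union $Z_a$ will satisfy
\begin{equation}\label{cover}
\Int Z_a\cup B_{a+1}\cup\dots\cup B_\nu=Y.
\end{equation}
The union $L_a$ of their boundaries will be a simple polyhedron, with three faces along each edge and four edges at each vertex. It will be in general position with the later surfaces $\Sigma_b$, $b>a$. At stage $0$ there are no cells.

To pass from $a-1$ to $a$, choose a base point in $\partial X\setminus\Sigma_a$ for each cell $X$. Each circle of $\Sigma_a\cap\partial X$ bounds a disk in $\partial X$ missing the base point, and these disks are nested or disjoint. Push their interiors slightly into $X$, the larger ones further, to obtain disjoint \emph{caps}. We push along a thin collar in which the later surfaces are vertical. Thus a cap meets the later surfaces in the same pattern as the disk it came from.

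Let $S$ be the surface obtained from $\Sigma_a$ by replacing each $\Sigma_a\cap X$ with the caps. It arises from spheres by surgery on disjoint curves and deletion of components, so it is a union of spheres. The new cells are the maximal small sides of these spheres, together with the parts of the old cells outside them. The latter are balls, since they are cut from balls by disks. The maximal diameter of a cell increases from $\Delta$ to at most $C(\Delta+\delta)$. As $\nu\leq C$, all cells have diameter at most $C\delta$.

A component of $\Sigma_a$ differs from the spheres it produces by mod $2$ cycles lying in nearby old cells, and these cycles bound in those cells. So each point of $B_a\setminus Z_{a-1}$ lies in the small side of some component of $S$. This proves \eqref{cover}.

\emph{Step 2. Proof of (a).}
We have $Z_\nu=Y$. The edges of $L_\nu$ form a graph. Disjoint neighborhoods of its components, disjoint neighborhoods of the remaining parts of the faces, and the open cells form a cover of multiplicity at most $3$. By (Y3), some component of the graph has diameter at least $2c_0$. Let $\Gamma$ be a thin regular neighborhood of it.

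The faces cut $\partial\Gamma$ along circles into planar surfaces, each contained in a cell. Span these circles by disjoint disks in $Y\setminus\Int\Gamma$, each disk lying in one of the two cells adjacent to its circle. Cutting along the disks leaves pieces whose boundary components are spheres of diameter at most $C\delta$. Since $\Gamma$ is connected, its complement is irreducible, so the pieces are balls. They have diameter at most $C\delta$ by (Y1). Thus $\Gamma$ is a $C\delta$-skeleton.

Using thin collars, we keep $L_{a-1}$ as close as we like to $\Sigma_1\cup\dots\cup\Sigma_{a-1}$. The edges created at stage $a$ lie in $\Sigma_a\cap L_{a-1}$. So we can arrange $\Gamma\subset A(t)$, which proves (a).

The vertices and edges of the chosen component, the disks, and the remaining balls give a handle decomposition of $Y$ with handles of diameter at most $C\delta$. The component is too large to be a single circular edge. Hence, up to diffeomorphism, the decomposition is one of finitely many determined by the number of vertices. To prove (b), it suffices to bound that number in terms of $\delta$ and $V$, to triangulate each model decomposition once, and to replace $\delta$ by $\delta/C$. In the rest of the proof, \emph{bounded} means bounded in terms of $\delta$ and $V$.

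\emph{Step 3. Choice of radii.}
By the coarea formula and lemma 2.1, some concentric sphere within distance $\delta$ of $Y$ has bounded $3$-dimensional volume. Using radial projection, we may assume that $Y$ itself does. For $a\neq b$ put
$$\rho_{ab}(x)=\min\Big\{\delta,\ \min_{j\neq a,b}|u_j(x)-s_j|\Big\}.$$
Call a circle of $\Sigma_a\cap\Sigma_b$ \emph{$J$-isolated} if its length is at most $\rho_{ab}(x)/J$ for one of its points $x$. We can choose radii in general position and a bounded $\lambda$ such that:
\begin{itemize}
\item[(i)] the surfaces $\Sigma_a$ have at most $\lambda$ triple points;
\item[(ii)] for every integer $J\geq1$, at most $\lambda J^3$ of the circles fail to be $J$-isolated;
\item[(iii)] the length of $\Sigma_a\cap\Sigma_b$ in any ball $B(x,\rho_{ab}(x))$ is at most $\lambda\rho_{ab}(x)$.
\end{itemize}

To see this, choose the radii independently and uniformly. By the coarea formula, the number of triple points and the lengths of the $\Sigma_a\cap\Sigma_b$ have bounded expectation. Given $s_a$ and $s_b$, a circle of length $\ell$ fails to be $J$-isolated with probability at most $CJ\ell/\delta$. So if $n_J$ is the number in (ii), then $\sum_JJ^{-3}n_J$ has bounded expectation. For (iii), push the length measure of $\Sigma_a\cap\Sigma_b$ forward by $u_j$, and apply the weak type maximal inequality on the line at the point $s_j$. For a large bounded $\lambda$, all three conditions hold with positive probability.

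\emph{Step 4. Counting.}
At stage $a$, a \emph{mark} is a vertex of $L_a$, a point where a later surface crosses an edge, or a point of $L_a$ lying on two later surfaces. A circle of $\partial X\cap\Sigma_b$, with $X$ a cell and $b>a$, is \emph{trivial} if it bounds a closed disk in $\partial X$ without marks. Let $m_a$ be the number of marks plus the number of nontrivial circles, summed over the cells. We have $m_0=0$. Assuming that $m_{a-1}$ is bounded, we carry out step 1 so that $m_a$ is bounded.

If $\partial X$ has a mark, put its base point outside all the unmarked disks just mentioned. Then caps on trivial circles have no marks. There are at most $m_{a-1}$ other caps, each with at most $m_{a-1}$ marks. Any other mark of stage $a$ is an old mark or one of the triple points in (i). So the number of marks is bounded, and hence so is the number of circles through marks.

A circle without marks crosses no edge, so it is of one of three kinds.
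\begin{itemize}
\item It lies on the boundary of an old cell. If it bounded an unmarked disk there, it bounds one in the new cell, obtained by replacing some subdisks by their unmarked caps.
\item It lies on a cap. If the cap has no marks, or if the circle is a copy of a trivial circle, then it bounds an unmarked disk in the cap. This uses the choice of base point.
\item It is a circle of $\Sigma_a\cap\Sigma_b$ disjoint from $Z_{a-1}$.
\end{itemize}
Boundedly many circles of the first two kinds are nontrivial. To handle the third kind we modify $S$ before forming the new cells.

\emph{Step 5. Removing parallel circles.}
For each $b>a$, consider the unmarked circles of the third kind that bound no unmarked disk in $S$. Since $S$ is a union of spheres with boundedly many marks, they fall into boundedly many families, where two circles of one family cobound an unmarked annulus. Let $m$ bound the total number of families and put $J=20\cdot5^m$. By (ii), the families with no $J$-isolated member contain boundedly many circles in all. From each other family choose a $J$-isolated circle, with a point $x$ as in the definition. Write $\rho(x)=\rho_{ab}(x)$.

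Balls $B(x,\rho(x)/10)$ and $B(x',\rho(x')/10)$ that belong to different pairs $\{a,b\}$ are disjoint, whether they arise at this stage or an earlier one. Indeed, each center lies on a surface outside the pair of the other, so $d(x,x')\geq\max\{\rho(x),\rho(x')\}$. We take all collars much thinner than the length of the shortest circle of any $\Sigma_i\cap\Sigma_j$. Then $L_{a-1}$ stays near the earlier surfaces and the earlier balls, and so the balls of the present stage miss $Z_{a-1}$.

The chosen circles lie in the closed balls of radius $\kappa\rho(x)$, where $\kappa=1/J$. Whenever two of the balls of radius $2\kappa\rho(x)$ meet, discard the center with smaller $\rho$ and multiply $\kappa$ by $5$. This ends with $\kappa\leq1/20$, and the chosen circles are still covered. By (iii) and the coarea formula, each remaining center has a closed ball $\beta$, of radius in $(\kappa\rho,2\kappa\rho)$, whose boundary is transverse to $S$ and meets $\Sigma_a\cap\Sigma_b$ in at most $\lambda J$ points.

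Replace each $S\cap\beta$ by disjoint disks in $\beta$ with the same boundary, transverse to $\Sigma_b$. The result is again a union of spheres. No marks are created, because $\beta$ meets only one later surface. A circle missing all the balls $\beta$ that bounded an unmarked disk still does. A circle missing these balls and belonging to the family of a chosen circle now bounds an unmarked disk too, since the annulus joining it to the chosen circle has been cut and capped. Circles inside a ball $\beta$ lie in the new disks and are trivial. Boundedly many circles meet the spheres $\partial\beta$. Hence $m_a$ is bounded.

It remains to check \eqref{cover}. The argument of step 1 still applies outside the balls $\beta$. The center of $\beta$ lies on $\Sigma_a\cap\Sigma_b$ and outside $Z_{a-1}$, so it belongs to some $B_j$ with $j>a$ and $j\neq b$. Since $\beta$ misses $\Sigma_j$, we have $\beta\subset B_j$. The diameter estimate is unaffected. By induction $L_\nu$ has boundedly many vertices, which proves (b).
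\end{proof}

Lemma 1.1 follows from the next two lemmas. The first uses disk surgery to contract a complex of disks, as in the work of Hensel, Osajda and Przytycki \cite{hop}.

\begin{lemma}
Let $\Gamma$ be a $\delta$-skeleton of a normalized sphere $Y$. Let $h_z\in\Diff_\delta(Y)$, $z\in S^k$, be a continuous family equal to the identity on a neighborhood of $\Gamma$. Then the family is homotopic in $\Diff_{C\delta}(Y)$ to the constant family at the identity.
\end{lemma}

\begin{proof}
Let $H=Y\setminus\Int\Gamma$, and let $D=\bigcup D_i$ be the disks that cut $H$ into small pieces. A \emph{disk of type $i$} is a properly embedded disk with boundary $\partial D_i$ which is transverse to $D$, also along its boundary, and which enters only pieces that come within $2\delta$ of $D_i$. Two disks are \emph{compatible} if their interiors are disjoint and they are transverse along any common boundary. Let $\mathcal P$ be the set of finite families of pairwise compatible disks containing at least two disks of each type, ordered by inclusion.

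We claim that the order complex of $\mathcal P$ is contractible. A finite subset of $\mathcal P$ involves finitely many disks. Among the circles in which their interiors meet $D$, choose one bounding a subdisk $\Delta\subset D$ of least area, and let it lie on the disk $W$. Then $\Int\Delta$ misses $W$ and every involved disk compatible with $W$. Replace the subdisk of $W$ bounded by $\partial\Delta$ with $\Delta$, and push the result off $W$ and $\Delta$, keeping its boundary fixed.

The new disk $W'$ meets $D$ in fewer circles, and it enters only pieces that $W$ entered. It is compatible with $W$ and with every involved disk compatible with $W$. For the families $\sigma$ containing $W$, the inclusions
$$\sigma\subset\sigma\cup\{W'\}\supset(\sigma\setminus\{W\})\cup\{W'\}$$
give a homotopy that replaces $W$ by $W'$. After finitely many steps no circles remain. Let $\sigma_0$ consist of two disks very close to each $D_i$, one on either side. Then $\sigma\subset\sigma\cup\sigma_0\supset\sigma_0$ completes the contraction.

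For $\sigma\in\mathcal P$, the two outermost disks of type $i$ bound a ball $\Lambda_i(\sigma)\subset H$. These balls are disjoint, and they have diameter at most $C\delta$ by (Y1). Let $\mathcal Z(\sigma)$ be the space of $g\in\Diff(H\text{ rel }\partial H)$ such that each $g(D_i)$ lies in $\Lambda_i(\sigma)$ and is compatible with the two outermost disks. Restriction to $D$ fibers $\mathcal Z(\sigma)$ over a product of spaces of disks in balls, and the fiber is a product of copies of $\Diff(D^3\text{ rel }\partial)$. So $\mathcal Z(\sigma)$ is weakly contractible by (T1). It increases with $\sigma$. Applying (Y1) to the image of each piece shows that its elements have displacement at most $C\delta$.

Choose $k+1$ strictly nested thin lenses around each $D_i$, each bounded by two compatible disks with boundary $\partial D_i$. Take a fine barycentric subdivision of $S^k$, with its vertices colored $0,\dots,k$. To a vertex $z$ of color $j$, assign the images under $h_z$ of the disks bounding the $j$-th lenses, perturbed to be transverse to $D$. If the subdivision is fine enough, the disks assigned to the vertices of any simplex form an element $\sigma\in\mathcal P$, and $h_z\in\mathcal Z(\sigma)$ throughout that simplex.

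This defines a map from $S^k$ to the order complex. Extend it simplicially over a triangulated cone, sending the cone point to a family $\sigma_0$ as above. Note that $\mathcal Z(\sigma_0)$ contains the identity. Now extend $h$ over the cone one simplex at a time, sending the cone point to the identity and sending each simplex into $\mathcal Z$ of its largest label. This gives the required homotopy on $H$. Straighten it near $\partial H$ and extend by the identity over $\Gamma$.
\end{proof}

\begin{lemma}
For every small $\delta>0$ there is an $\epsilon=\epsilon(\delta,V)\in(0,\delta)$ such that every normalized sphere $Y$ has two $C\delta$-skeleta $\Gamma,\Gamma'$ with the following property. For each continuous family $h_z\in\Diff_\epsilon(Y)$, $z\in S^k$, $k\leq4$, there is a continuous family $g_z\in\Diff_{C\delta}(Y)$ equal to $h_z$ near $\Gamma$ and to the identity near $\Gamma'$.
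\end{lemma}

\begin{proof}
The numbers $w_0,t,\tau,\epsilon$ below are chosen in this order and depend only on $\delta$ and $V$.

\emph{Step 1. Separating two skeleta.}
Let $n(s)$ be the size of a maximal $s$-separated subset of $Y=S(p,1)$, and let $m(s)=\Vol\{|d(p,\cdot)-1|<s\}$. Lemma 2.1 gives $m(s)\leq Cn(s)s^4$. Move each point of the subset radially by $s/4$ and take the ball of radius $s/8$ about it. These balls are disjoint, so
$$m(s)-m(s/8)\geq C^{-1}n(s)s^4.$$
Thus $m(s/8)\leq(1-C^{-1})m(s)$, and $n(s)s^4\to0$ as $s\to0$, uniformly in $Y$. Consequently, for any four $1$-Lipschitz functions on $Y$, the $s$-neighborhood of their joint image in $\mathbb R^4$ has measure tending to zero uniformly.

Take two $\delta$-systems with independent uniformly distributed radii, and denote their sets $A(\cdot)$ by $A^1,A^2$. For a suitable $w_0<\delta$, the sets $A^1(4w_0)$ and $A^2(4w_0)$ are disjoint with probability at least $3/4$. Take a third independent system, so fine that lemma 2.2(a) produces $w_0$-skeleta from it. For a suitable $t<w_0$, the sets $A^1(2t)$ and $A^3(2t)$ are disjoint with probability at least $3/4$. Fix radii in general position with both properties. Choose a $C\delta$-skeleton $\Gamma\subset A^1(t)$ and a $w_0$-skeleton $\Gamma'\subset A^3(t)$.

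Let $O_0$ be the union of $\Gamma'$ and the balls of radius $2w_0$ about the points of $A^2(w_0)$. It is connected and $d(\Gamma,O_0)\geq t$. By lemma 2.2(b), triangulate $Y$ with mesh $t/100$ and a number of simplices bounded in terms of $\delta$ and $V$. Let $K$ and $O$ be second derived neighborhoods of the unions of the simplices meeting $\Gamma$ and $O_0$, respectively. They are connected and large, and $d(K,O)\geq t/2$. Put
$$Q=Y\setminus\Int O,\qquad P=Q\setminus\Int K,\qquad P_z=Q\setminus\Int h_z(K).$$
We will construct diffeomorphisms $P\to P_z$ that equal $h_z$ on $\partial K$ and the identity on $\partial O$.

\emph{Step 2. A slab in $Q$.}
Using the second system, define $u=\pm\min_a|u_a-s_a|$, with the plus sign at points lying in an even number of the $B_a$. This function is $1$-Lipschitz. At a point of $Q$, at most one index satisfies $|u_a-s_a|<w_0$. Hence $Q\cap\{u>-w_0\}$ is the disjoint union of the relatively open sets
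$$\{x\in Q:\ \sigma_a(u_a(x)-s_a)>-w_0\text{ for all }a\},$$
where $\sigma\in\{\pm1\}^\nu$ has an even number of minus signs. Every point has some $u_a\leq\delta$. So if such a set is nonempty, then some $\sigma_a=-1$, and $u_a<4\delta$ on the whole set. The components of $Q\cap\{u>-w_0\}$ therefore have diameter at most $8\delta$. The same holds for $Q\cap\{u<w_0\}$.

For $0<w<w_0$, let $E_w^\pm$ be the union of the components of $Q\cap\{\pm u\geq w\}$ that meet $\partial O$. These sets are compact. Put $U_w=Q\setminus(E_w^+\cup E_w^-)$, which increases with $w$. We need two properties.
\begin{itemize}
\item[(U1)] A connected subset of $Q$ of diameter at most $\tau$ that meets $U_w$ lies in $U_{w+\tau}$.
\item[(U2)] The components of $Q\setminus E_w^+$ and of $Q\setminus E_w^-$ have diameter at most $40\delta$.
\end{itemize}
For (U1), if the subset met $E^\pm_{w+\tau}$, it would lie in $\{\pm u\geq w\}$ and hence in $E^\pm_w$.

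For (U2), consider a path in $Q\setminus E_w^-$. Its intersection with $\{u\leq-w\}$ lies in an open and closed subset of $Q\cap\{u\leq-w\}$ missing $\partial O$. This subset has a compact manifold neighborhood in $\Int Q\cap\{u<0\}$ whose boundary lies in $\{u>-w\}$. Each component of the neighborhood has diameter at most $8\delta$, so it lies in the small side of one of its boundary components. Reroute the path along the boundaries of the maximal such small sides. The new path lies in $Q\cap\{u>-w\}$, and each endpoint has moved by at most $16\delta$. This proves (U2) for $E_w^-$, and the other case is the same.

The manifolds $P\cap U_w$ and $P_z\cap U_w$ are irreducible. Indeed, a sphere in either is small by (U2), while every component of the complement of the interior is large.

\emph{Step 3. A surface that remains incompressible in a wider slab.}
A \emph{$w$-wall} is a compact properly embedded surface $G\subset P\cap U_w$ that is the common frontier in a decomposition $P=P^+\cup P^-$ with $P\cap E_w^\pm\subset P^\pm$. Its complexity is the sum of $(2-\chi)^2$ over its components. Let $c(w)$ be the least complexity of a $w$-wall, a nonincreasing function of $w$.

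The frontier of a derived neighborhood of the simplices of $P$ meeting $\{u\geq0\}$ is a $w_0/2$-wall. So $c(w_0/2)\leq c_1$ for an integer $c_1=c_1(\delta,V)$. Put $\tau=w_0/(40(c_1+1))$. Then $c(w)=c(w+10\tau)$ for some $w\geq w_0/2$ with $w+10\tau<w_0$. Fix this $w$ and a $w$-wall $G$ of least complexity, and write
$$N^j=P\cap U_{w+j\tau},\qquad N_z^j=P_z\cap U_{w+j\tau}\qquad(0\leq j\leq10).$$

The surface $G$ has no closed components. The small side of such a component would lie in $\Int N^0$, and we could delete all components in it. Compression lowers complexity, so by the loop theorem $G$ is $\pi_1$-injective in $N^{10}$. The pieces $X$ into which $G$ cuts $P$ have diameter at most $40\delta$ by (U2). Every piece meets $\partial P$. So the components of the complement of a piece are large, and the pieces are irreducible.

\emph{Step 4. Splitting along a surface.}
By (Y2), there are homotopies from the identity to $h_z$ and to $h_z^{-1}$ with tracks of diameter at most $C\epsilon$, continuous in $z$. Stop them at time $\zeta(x)$, where $\zeta=1$ within $t/8$ of $K$ and $\zeta=0$ within $t/8$ of $O$. For small $\epsilon$ this gives smooth maps
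$$f_z:P\to P_z,\qquad\bar f_z:P_z\to P,$$
which preserve interiors and are inverse diffeomorphisms near the boundaries. By (Y2) again, both composites are homotopic to the identity rel boundary. Choose $\epsilon$ so that all these tracks have diameter at most $\tau$. By (U1), each of these maps and homotopies raises the index $j$ of $N^j$ or $N_z^j$ by at most one.

\emph{Claim.} Let $j\leq7$, and let $F\subset N^j$ be a compact two-sided properly embedded surface without closed components, $\pi_1$-injective in $N^{j+3}$. Then $\bar f_z$ is homotopic rel boundary to a map $\phi$ that is transverse to $F$ and takes $\phi^{-1}(F)$ diffeomorphically onto $F$. The homotopy has compact support in $N_z^{j+2}$ and carries that set into $N^{j+3}$. The same holds with $P$ and $P_z$ exchanged.

To prove this, start with $\phi=\bar f_z$, made transverse to $F$, and put $F'=\phi^{-1}(F)\subset N_z^{j+1}$. Applying $f_z$ shows:
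\begin{itemize}
\item[($*$)] a loop in $F'$ whose image is null-homotopic in $F$ is null-homotopic in $N_z^{j+2}$.
\end{itemize}
Now perform the usual surgery on the map \cite[Lemma 6.5]{hempel}. Since $F$ is $\pi_1$-injective in the irreducible manifold $N^{j+3}$, any compression of $F'$ in $N_z^{j+2}$ is realized by a homotopy of the stated kind. So is the deletion of a sphere component together with the components in the ball it bounds. These operations preserve ($*$): a loop in the new surface can be pushed off the added disks, and it is then a loop in the old surface with the same image.

The process ends with $F'$ incompressible in $N_z^{j+2}$ and without sphere components. By ($*$), the map $F'\to F$ is $\pi_1$-injective on each component. The components of $F$ have free fundamental groups, so $F'$ has no closed components. As $\partial F'\to\partial F$ is a diffeomorphism, the components correspond bijectively and each is mapped with degree $\pm1$. Thus $F'\to F$ is a homotopy equivalence, and it is homotopic rel boundary to a diffeomorphism. Extending this homotopy over a collar of $F'$ proves the claim.

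\emph{Step 5. The map on $G$.}
Let $\mathcal E_z$ be the space of proper embeddings $G\to N_z^4$ homotopic to $f_z|_G$ rel $\partial G$ in $N_z^4$. Apply the claim to $G$ with $j=0$, and let $e$ be the inverse of $\phi:\phi^{-1}(G)\to G$. Then
$$e\simeq f_z\bar f_ze\simeq f_z\phi e=f_z|_G\quad\text{in }N_z^4,$$
so $\mathcal E_z$ is nonempty.

For any $e\in\mathcal E_z$, the map $\bar f_ze$ is homotopic in $N^5$ to the inclusion of $G$. Hence $e$ is $\pi_1$-injective in $N_z^9$, and $\mathcal E_z$ is weakly contractible by (T3). The union of the $\mathcal E_z$ is open in a fiber bundle over $S^k$. Its projection is thus a microfibration with weakly contractible fibers, and so a Serre fibration \cite[Lemma 2.2]{weiss}. Choose a section $e_z$.

\emph{Step 6. The map on the pieces.}
Call $\psi:P\to P_z$ \emph{adapted} if it satisfies two conditions:
\begin{itemize}
\item it is transverse to $e_z(G)$, with $\psi^{-1}(e_z(G))=G$ and $\psi|_G=e_z$;
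\item it is homotopic to $f_z$ rel boundary by a homotopy with compact support in $N^8$ that carries $N^8$ into $N_z^9$.
\end{itemize}

Adapted maps exist. The claim, applied to $f_z$ and $e_z(G)$ with $j=4$, gives a map $\psi_0$ and an embedding $e':G\to N^6$ with $\psi_0e'=e_z$. As in step 5, $e'$ is homotopic in $N^8$ to $\bar f_ze_z$, and hence to the inclusion. By (T3), an ambient isotopy supported in $N^8$ and fixing $\partial P$ moves the inclusion to $e'$. Precompose $\psi_0$ with its final map.

An adapted map sends each piece $X$ to a component $X_z$ of $P_z$ cut along $e_z(G)$. It is a diffeomorphism on the boundaries of the cut manifolds. So $X\mapsto X_z$ is a bijection, and each map $X\to X_z$ has degree $\pm1$. The boundary of $X_z$ consists of $f_z(X\cap\partial P)$ and of components of $e_z(G)$ meeting that set. By (U2) and (Y1),
\begin{equation}\label{near}
\diam(X\cup X_z)\leq C\delta .
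\end{equation}
In particular $X_z$ is irreducible, for the same reason as $X$.

The surface $\phi^{-1}(G)$ of step 5 is isotopic to $e_z(G)$ rel boundary, so $\phi$ gives a map $X_z\to X$ of degree $\pm1$ as well. Maps of degree $\pm1$ are surjective on fundamental groups. By (T4), $\psi|_X$ induces an isomorphism on $\pi_1$. It is therefore a homotopy equivalence of aspherical manifolds.

Its homotopy class rel $\partial X$ does not depend on $\psi$. Indeed, two adapted maps are homotopic by a homotopy supported in a compact submanifold $D$ of $N^8$ containing $G$, and carrying $D$ into $N_z^9$. The tracks of points of $G$ are loops. They are null-homotopic, because each component of $G$ reaches $\partial P$. Cut $D$ along $G$. The two maps agree on the boundary of the cut manifold, and they send any path with endpoints on that boundary to paths that are homotopic in $N_z^9$. Since $e_z$ is $\pi_1$-injective, these paths are also homotopic in $N_z^9$ cut along $e_z(G)$. That manifold is aspherical, so the two maps are homotopic in it rel boundary.

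These homotopy classes vary continuously with $z$. For $z'$ near $z$, there is a diffeomorphism $P_z\to P_{z'}$ close to the identity that takes $e_z$ to $e_{z'}$ and $f_z|_{\partial P}$ to $f_{z'}|_{\partial P}$. Its composite with a map adapted to $z$ becomes adapted to $z'$ after a small homotopy away from $G$.

By (T2), the diffeomorphisms $X\to X_z$ in these classes form a bundle over $S^k$ with weakly contractible fibers. Choose a section for each $X$. The sections agree with $e_z$ on $G$ and with $f_z$ on $\partial P$. Together with $h_z$ on $K$ and the identity on $O$, they define the family $g_z$. Its displacement is at most $C\delta$ by \eqref{near}.
\end{proof}

\begin{proof}[Proof of lemma 1.1]
Normalize the sphere, and take $\epsilon$ and $g_z$ from lemma 4.2. In the factorization $h_z=g_z\circ(g_z^{-1}h_z)$, both factors have displacement at most $C\delta$. The first is the identity near $\Gamma'$, and the second is the identity near $\Gamma$. Apply lemma 4.1 to each factor, and replace $\delta$ by $\delta/C$.
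\end{proof}

The last proof uses a smooth form of the wrapping construction of Edwards and Kirby \cite{ek}. We wrap only in the radial direction, where points move at unit speed, so no control of the exponential map is needed.

\begin{proof}[Proof of lemma 2.3]
\emph{Step 1. Cutting off a small isotopy.}
Let $\rho\leq1/20$ and $\epsilon\leq10^{-4}\rho$. Let $h_s:B(q,4\rho)\to M$, $0\leq s\leq1$, be a smooth isotopy of the inclusion with displacement at most $\epsilon$. We construct a diffeomorphism $g$ of $M$ such that:
\begin{itemize}
\item $g$ is supported in $B(q,4\rho)$ and equals $h_1$ on $B(q,3\rho)$;
\item $g$ has displacement at most $C\epsilon$;
\item $g(x)=x$ whenever all the $h_s$ are the identity on $B(x,C\epsilon)\cap B(q,4\rho)$.
\end{itemize}
The construction will depend smoothly on any further compact set of parameters.

Use polar coordinates $(v,\ell)\in S^3\times(-20,20)$, where $\ell=(d(q,\cdot)-3\rho)/(100\epsilon)$. Then $h_s$ changes $\ell$ by at most $1/100$. Regard this region as part of $S^3\times\mathbb R$, and let $T(v,\ell)=(v,\ell+4)$. Let $\omega$ be a diffeomorphism of the $\ell$-coordinate, supported in $(-2.5,3)$ and equal to $T$ on $[-2.2,-1.8]$. Extend $\omega_s=h_s\omega h_s^{-1}$ by the identity, and put
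$$k_s=T\omega_s^{-1}\omega T^{-1}h_s\qquad\text{on }S^3\times(-3,3).$$

For $\ell\leq1$ we have $k_s=h_s$. Near $\ell=2$ we have
$$k_s=T\omega_s^{-1}h_s=Th_s\omega^{-1}=Th_sT^{-1}.$$
So the restriction of $k_s$ to $|\ell|\leq2$ extends to a $T$-equivariant local diffeomorphism of $S^3\times\mathbb R$, still denoted $k_s$. Moreover $k_0$ is the identity.

Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. By periodicity, the map
$$k(v,\ell)=k_{\zeta(\ell/L)}(v,\ell)$$
is a local diffeomorphism when $L$ is large. It is proper, and hence a diffeomorphism of $S^3\times\mathbb R$. Conjugate it by a diffeomorphism of the $\ell$-coordinate that fixes $(-\infty,1]$ and takes $[1,2L]$ to $[1,2]$. The result equals $h_1$ for $-2\leq\ell\leq1/2$ and the identity for $\ell\geq2$. It extends to the desired diffeomorphism $g$.

To estimate the displacement, measure the $v$-coordinate by the distance of $M$ on $S(q,3\rho)$. The formula for $k_s$ applies $h_s^{\pm1}$ at most three times, at points within $2000\epsilon$ of that sphere. Each application changes $v$ by at most $C\epsilon$, and all the other maps preserve $v$. So $g$ has displacement at most $C\epsilon$, regardless of $L$. If all $h_s$ fix the segment $\{v\}\times(-20,20)$ pointwise, then so does $g$. This gives the third property.

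\emph{Step 2. Removing the dependence on $p$.}
By lemma 2.1 there is a $\nu=\nu(V)$, independent of $\rho\leq1/20$, such that a maximal $\rho$-separated subset of $M$ splits into $\nu$ classes, each $10\rho$-separated. Fix $\rho=1/(20\nu)$ and put $R_j=1-10j\rho$. We modify the family once for each class. After $j$ modifications it will consist of embeddings $\Phi_p:B(p,R_j)\to M'$ of displacement at most $\delta_j=C^j\delta$. Choose $\delta$ so that $C\delta_\nu$ is much smaller than $\rho$.

Let $q$ belong to class $j+1$, and let $d(p,q)\leq R_j-5\rho$. Let $p_s$ be the minimizing geodesic from $q$ to $p$, and put
$$h_s=\Phi_q^{-1}\Phi_{p_s}\quad\text{on }B(q,4\rho).$$
This is well defined. Indeed, the ball of radius $4\rho+3\delta_j$ about $\Phi_q(q)$ in $M'$ is connected and misses $\Phi_q(S(q,5\rho))$, so it lies in the image of $\Phi_q$. The isotopy has displacement at most $2\delta_j$, and step 1 gives diffeomorphisms $g_{q,p}$ depending smoothly on $p$.

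Replace $\Phi_p$ by $\Phi_pg_{q,p}^{-1}$ on each of the disjoint balls $B(q,4\rho)$, and restrict to $B(p,R_{j+1})$. Only centers $q$ with $d(p,q)<R_j-6\rho$ affect this restriction, so the new family is smooth in $p$. On $B(q,2\rho)$ each new map agrees with the old $\Phi_q$, and so does not depend on $p$. If the old maps were independent of $p$ on $B(x,C\delta_j)$, their common value at $x$ is unchanged.

After $\nu$ modifications, $\Phi_p(x)$ is independent of $p$ on every ball $B(q,\rho)$, and these balls cover $M$. We obtain a local diffeomorphism $\Phi:M\to M'$ of displacement at most $\delta_\nu$ that is injective on balls of radius $1/2$. Two points with the same image are within $2\delta_\nu$ of each other, so $\Phi$ is injective. Since $M$ is compact and $M'$ is connected, $\Phi$ is a diffeomorphism.
\end{proof}

\end{document}
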